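\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,bbm}
\numberwithin{equation}{section}
\newcommand{\Id}{\mathbbm{1}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Wi}{\mathbb{W}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Bt}{\mathcal{A}_{2\to1}}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}

\title{Optimal strong approximation of TASEP by the Airy$_{2\to1}$ process and the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle\sloppy

\begin{abstract}
Borodin, Ferrari and Sasamoto proved that the particle positions of the half-flat TASEP converge to the Airy$_{2\to1}$ process in the sense of finite-dimensional distributions. We show that the two processes can be coupled so that, on a compact interval, their uniform distance is of order $t^{-1/3}\log t$, and that no coupling does better. The same holds for every initial profile of at most linear growth, with the KPZ fixed point as limit. For the half-flat finite-dimensional distributions the exact rate is $t^{-1/3}$. The proof uses a Fredholm formula for the probability of a whole path. It also shows that the increments of the KPZ fixed point have a bounded density with respect to Brownian motion.
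\end{abstract}

\section{Introduction}
The large time fluctuations of a growth model in the KPZ class depend on its initial shape. For the totally asymmetric simple exclusion process (TASEP), curved shapes lead to the Airy$_2$ process and flat ones to the Airy$_1$ process \cite{Sas,BFPS}. Borodin, Ferrari and Sasamoto \cite{BFS} started the particles from $2\Z_-$, where both shapes occur, and found the process $\Bt$ which governs the region between them.

Their theorem has since become a special case of the convergence of TASEP to the KPZ fixed point, proved for general initial data by Matetski, Quastel and Remenik \cite{MQR}. Convergence is now also known jointly in the initial data \cite{DOV,DV} and for other models \cite{ACH}. These theorems give no rate. The rates known to us concern one-point distributions for special initial data, see e.g.\ \cite{EK,Bor}. The closest work is that of Ferrari and Frings \cite{FF}, who identify the correction of order $t^{-1/3}$ for step and alternating initial conditions, and who point out the difficulty of controlling the error in the lower tail.

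In this paper we find the rate for the whole process and for general initial data. In microscopic units, the positions of order $t^{2/3}$ consecutive particles can be matched with the limit process up to $\Or(\log t)$, and this order is optimal. This is the accuracy of the Koml\'os--Major--Tusn\'ady (KMT) approximation of a random walk \cite{KMT}.

The idea is to compute the density of the TASEP path with respect to a random walk, to compare it with a limiting density with respect to Brownian motion, and to apply KMT to the two reference measures. We start from the kernel of \cite{MQR}. We also use the path integral form of Fredholm determinants \cite{BCR,MQR} and the signed measures on interlacing configurations of \cite{Sas,BFPS}. The main difficulty is the lower tail, where the determinant is small and its kernel is large. It is overcome by the following observation: the density is the product of a distribution function and of a resolvent entry, and this entry is \emph{monotone} in the path.

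The limiting density is of interest in itself. The Airy$_2$ process is absolutely continuous with respect to Brownian motion \cite{CH}, with a bounded density \cite{Dau}. For general initial data, absolute continuity is due to Sarkar and Vir\'ag \cite{SV}. Tassopoulos and Sarkar obtained a quantitative version, which gives finite entropy, and mutual absolute continuity \cite{TS,TS2}. Hammond conjectured that the density lies in every $L^p$ (see \cite[Conjecture~1.3]{Ham}, and \cite{TS} for the formulation meant here). For initial data of at most linear growth we prove that it is bounded.

\emph{Outline.} Section~\ref{SectModel} contains the results. In Section~\ref{SectKernel} we derive the finite time formulas and define their limits. The asymptotic analysis is in Section~\ref{SectAnalysis}, and Section~\ref{SectFDD} treats finite-dimensional distributions. Appendix~\ref{AppTails} collects tail estimates, and Appendix~\ref{AppCut} removes a cutoff on the initial data.

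\section{Model and results}\label{SectModel}
The particles of the TASEP on $\Z$ have positions $x_k(t)>x_{k+1}(t)$. Each one tries to jump one step to the right at rate $1$, and succeeds if the site is empty. A particle at $+\infty$ is absent. Set
\[
\e=(t/2)^{-1/3},\qquad \delta=\e\log(1/\e),\qquad n(\tau,t)=[t/4+\tau\e^{-2}].
\]
We call $u(n,x)=-\e(x+2n-t/2)$ the \emph{height} of the position $x$ at label $n$. The rescaled process is
\[
h_t(\tau)=u\big(n,x_n(t)\big),\qquad n=n(\tau,t).
\]
Fix $L\ge1$, put $I=[-L,L]$, and write $\|\cdot\|_I$ for the uniform norm on $I$. Unless stated otherwise, the constants $C,c>0$ depend only on $L$, and $t\ge t_0(L)$.

\begin{defin}[Initial data]\label{Defin}
Let $\cF_L$ be the set of upper semicontinuous $f:\R\to[-\infty,\infty)$ with $f(y)\le L(1+|y|)$ and $\sup_If\ge-L$. The TASEP with profile $f$ starts from
\[
x_k(0)=\min_{j\le k}(b_j-k+j),\qquad b_j=\lfloor-2j-f_j/\e\rfloor,\qquad f_j=\sup_{[(j-1)\e^2,\,j\e^2)}f .
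\]
We denote by $\h$ the KPZ fixed point at time $1$ started from $f$.
\end{defin}

The profile equal to $0$ on $[0,\infty)$ and to $-\infty$ elsewhere gives $x_k(0)=-2k$, $k\ge1$, the \emph{half-flat} condition of \cite{BFS}. In this case $\h(\tau)=\Bt(\tau)-\min\{0,\tau\}^2$, and the process $X_t$ of \cite{BFS} equals $h_t(\tau)+\min\{0,\tau\}^2$ up to a deterministic rounding error of at most $2\e$. Thus the results below apply to $X_t$ and $\Bt$, with other constants.

\begin{thm}\label{ThmMain}
Let $f\in\cF_L$.
\begin{itemize}
\item[(a)] There is a coupling of $h_t$ and $\h$ with $\Pb(\|h_t-\h\|_I>C\delta)\le C\delta$.
\item[(b)] In every coupling, $\Pb(\|h_t-\h\|_I<\delta/10)\le Ce^{-1/\e}$.
\end{itemize}
In particular, the L\'evy--Prokhorov distance between $h_t$ and $\h$ for the norm $\|\cdot\|_I$ lies between $c\,t^{-1/3}\log t$ and $C\,t^{-1/3}\log t$.
\end{thm}

All Brownian motions have variance $2$ per unit time. Let $\Wi$ be the measure on $C(I)$ given by a Brownian motion whose starting point is distributed according to Lebesgue measure.

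\begin{thm}\label{ThmDensity}
For $f\in\cF_L$, the law of $\h|_I$ has a density with respect to $\Wi$ which is at most $C\exp\big(-|\gamma(-L)|-c(\min\gamma)_-^3\big)$. Consequently, $\h(\cdot)-\h(-L)$ has a density bounded by $C$ with respect to Wiener measure on $I$.
\end{thm}

\begin{thm}\label{ThmFDD}
For $\tau_1,\dots,\tau_k\in I$ let
\[
d_t=\sup_{s_1,\dots,s_k}\Big|\Pb\Big(\bigcap_{i=1}^k\{h_t(\tau_i)\le s_i\}\Big)-\Pb\Big(\bigcap_{i=1}^k\{\h(\tau_i)\le s_i\}\Big)\Big|.
\]
For $f\in\cF_L$ one has $ct^{-1/3}\le d_t\le Ct^{-1/3}\log t$, with constants independent of $k$. For the half-flat initial condition, $d_t\le C_kt^{-1/3}$.
\end{thm}

\noindent\textbf{A remark on initial conditions.} Every configuration arises from a profile: put $f((k-1)\e^2)=-\e(x_k(0)+2k)$ and $f=-\infty$ elsewhere. The profile may depend on $t$, since the constants are uniform over $\cF_L$. By the monotone coupling, Theorem~\ref{ThmMain}(a) survives a displacement of each initial position by $\Or(\log t)$.

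We treat one time and, as in the transition region of \cite{BFS}, density $1/2$. We do not decide whether the logarithm in Theorem~\ref{ThmFDD} is needed for general $f$.

\section{Kernel and its scaling limit}\label{SectKernel}
In this section and in all the propositions below, $f\in\cF_L$ equals $-\infty$ outside $[-J,J]$, where $J=\e^{-1/3}$.

\subsubsection*{Finite time formulas}
Let $Q(x,y)=2^{y-x}\Id_{[y<x]}$, so that $Q^{-1}(x,y)=2\cdot\Id_{[y=x+1]}-\Id_{[y=x]}$. With $q=1-\rho e^{\I\phi}$ and any $\rho\in(0,1)$, put
\begin{equation}\label{eqS}
\begin{split}
S_n(d)&=\frac1{2\pi}\int_{-\pi}^{\pi}(1+q)^n(1-q)^{-n-d}e^{-tq/2}\,\dx\phi,\\
\bar S_n(d)&=\frac1{2\pi}\int_{-\pi}^{\pi}(1+q)^{n+d-1}(1-q)^{1-n}e^{-tq/2}\,\dx\phi .
\end{split}
\end{equation}
Choose $k_0$ with $b_k=\infty$ for $k\le k_0$. Let $(Y_k)_{k\ge k_0}$ be the walk with transition matrix $Q$, and $\sigma=\min\{k:Y_k>b_{k+1}\}$. Define
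\begin{equation}\label{eqKhat}
\widehat K(n,x;n',x')=\sum_zS_{n-k_0}(x-z)\,\E_{Y_{k_0}=z}\big[\bar S_{n'-\sigma}(x'-Y_\sigma)\Id_{[\sigma<\infty]}\big].
\end{equation}
Theorem~2.6 of \cite{MQR} states that
\begin{equation}\label{eqMQR}
\Pb\Big(\bigcap_i\{x_{n_i}(t)\ge a_i\}\Big)=\det(\Id-\chi K_t\chi),\quad K_t(n;n')=-Q^{n'-n}\Id_{[n<n']}+\widehat K(n;n'),
\end{equation}
where $\chi(n_i,x)=\Id_{[x<a_i]}$. There $\sigma$ is defined with $x_{k+1}(0)$ in place of $b_{k+1}$. This is the same time, since $Y$ is strictly decreasing. From \eqref{eqS} one reads off $QS_n=S_{n-1}$, which makes the choice of $k_0$ irrelevant, and
\begin{equation}\label{eqQK}
Q\widehat K(n;n')=\widehat K(n-1;n'),\qquad \widehat K(n;n')Q^{-1}=\widehat K(n;n'-1).
\end{equation}
Since $S_n(d)=0$ for $d<-n$, the sums in \eqref{eqKhat} are finite, and $\widehat K(n,x;\cdot)=0$ for all sufficiently negative $x$.

Let $n_\pm=n(\pm L,t)$, $m=n_+-n_-$, and write $\mathbf x_i=x_{n_-+i}(t)$ for $0\le i\le m$. For an integer $M$, to be chosen later, put
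\[
A^\sharp=\widehat K(n_+;n_+)\,\Id_{[x\le M]}\,Q^{-m}.
\]
A \emph{barrier} is a sequence $a=(a_0,\dots,a_m)$ in $\Z\cup\{-\infty\}$ with $a_i\le M+1$. Let $N_a(x,x')$ be the probability that the walk goes from $(0,x)$ to $(m,x')$ and is at least $a_i$ at each time $i$. Put $H_a=Q^m-N_a$. Similarly, let $\alpha_{i,y}(x)$ be the probability to go from $(0,x)$ to $(i,y)$ respecting $a$ at the times before $i$. Let $\beta_{j,y}(x')$ be the probability to go from $(j,y)$ to $(m,x')$ respecting $a$ at the times after $j$.

\begin{prop}\label{PropFinite}
(a) $F_t(a):=\Pb(\mathbf x_i\ge a_i\text{ for all }i)=\det(\Id-A^\sharp H_a)>0$. Hence $R^t_a=(\Id-A^\sharp H_a)^{-1}A^\sharp$ exists.

(b) Let $M\ge g_i>\dots>g_j$ and $W(g)=\prod_{l=i}^{j-1}Q(g_l,g_{l+1})$. If $a_i=g_i+1$ and $a_{l+1}=g_l$ for $i\le l<j$, then
\begin{equation}\label{eqPinned}
\Pb\big(\mathbf x_l=g_l\text{ for }l\in[i,j],\ \mathbf x_l\ge a_l\text{ for }l\notin[i,j]\big)=W(g)\,F_t(a)\,\beta_{j,g_j}^{T}R^t_a\,\alpha_{i,g_i}.
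\end{equation}

(c) For $M\ge g_0>\dots>g_m$ let $g^+=(g_0+1,g_0,\dots,g_{m-1})$ and $\cR_t(g)=\e^{-1}R^t_{g^+}(g_m,g_0)$. Then
\begin{equation}\label{eqZt}
Z_t(g):=\frac{\Pb(\mathbf x=g)}{\e W(g)}=F_t(g^+)\,\cR_t(g).
\end{equation}
Among such sequences with given $g_0$ and $g_m$, the function $\cR_t$ is nondecreasing in $g$.
\end{prop}
\begin{proof}
(a) Positions below the support of the rows of $\widehat K$ do not contribute to \eqref{eqMQR}: in a minor containing some, the lowest one has a zero row. The walk is monotone, so we may regard all kernels as matrices on a large finite interval. By \eqref{eqQK}, for $x,x'\le M$ the kernel $\widehat K(n_-+i;n_-+j)$ equals $Q^{m-i}A^\sharp Q^j$. Thus $K_t=-T+UA^\sharp U'$ with $T_{ij}=Q^{j-i}\Id_{[i<j]}$, $U_i=Q^{m-i}$ and $U'_j=Q^j$. As $T$ is nilpotent, the determinant equals $\det\big(\Id-A^\sharp U'\chi(\Id+\chi T\chi)^{-1}\chi U\big)$. Expanding the inverse gives
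\[
U'\chi(\Id+\chi T\chi)^{-1}\chi U=\sum_{p\ge1}(-1)^{p-1}\sum_{i_1<\dots<i_p}Q^{i_1}\chi Q^{i_2-i_1}\chi\cdots\chi Q^{m-i_p},
\]
which is $H_a$ by inclusion--exclusion. The probability is clearly positive.

(b) The function $N\mapsto\det(\Id-A^\sharp Q^m+A^\sharp N)$ is a linear combination of the minors of $N$. For increasing sequences $y,y'$ of length $p$,
\[
\det[Q(y_r,y'_s)]_{r,s\le p}=\prod_rQ(y_r,y_r')\,\Id_{[y_1'<y_1\le y_2'<y_2\le\cdots]}.
\]
Suppose first that $i=0$ and $j=m$. By Cauchy--Binet, a $p\times p$ minor of $N_a$ is the weight of $p$ interlacing walks whose lowest one respects $a$. The probability of $\{\mathbf x=g\}$ is the alternating sum of $F_t$ over the barriers with entries in $\{g_l,g_l+1\}$. This sum keeps exactly the families whose lowest walk is $g$. That walk has weight $W(g)$, and the other $p-1$ walks are only required to interlace and to respect $g^+$.

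Row $g_0$ and column $g_m$ of $N_{g^+}$ vanish, as do all lower ones. Hence the resulting sum is $W(g)$ times the difference between the minors of $N_{g^+}+e_{g_0}e_{g_m}^T$ and of $N_{g^+}$, where $e_y$ is the unit vector at $y$.

For general $i,j$, apply this to the factor of $N_a$ belonging to $[i,j]$ and use Cauchy--Binet again. With $\alpha=\alpha_{i,g_i}$ and $\beta=\beta_{j,g_j}$, the probability is
\[
W(g)\big[\det(\Id-A^\sharp H_a+A^\sharp\alpha\beta^T)-\det(\Id-A^\sharp H_a)\big],
\]
which is \eqref{eqPinned}.

(c) Formula \eqref{eqZt} is the case $i=0$, $j=m$. For the monotonicity it suffices to raise one coordinate $g_j$, $0<j<m$, by one, giving a decreasing sequence $\tilde g$. Let $a=g^+$, $\tilde a=\tilde g^+$, $\alpha=\alpha_{j+1,g_j}$ and $\beta=\beta_{j+1,g_j}$. Then $H_{\tilde a}-H_a=\alpha\beta^T$, so
\[
R^t_{\tilde a}(g_m,g_0)-R^t_a(g_m,g_0)=(R^t_a\alpha)(g_m)\,(\beta^TR^t_{\tilde a})(g_0).
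\]
The second factor is nonnegative by \eqref{eqPinned}, applied on $[0,j+1]$ to $(\tilde g_0,\dots,\tilde g_j,g_j)$.

For the first factor, let $a^*$ be $a$ with $a_{j+1}$ lowered to $g_{j+1}+1$. Since $a_j>g_j$, we have $\alpha_{j+1,y}=2^{y-g_j}\alpha$ for all $y\le g_j$. So \eqref{eqPinned}, applied on $[j+1,m]$ to $(g_{j+1},\dots,g_m)$, gives $(R^t_{a^*}\alpha)(g_m)\ge0$. For the same reason $H_a-H_{a^*}=\alpha\beta_*^T$ for some vector $\beta_*$. The rank one formula then gives $F_t(a)R^t_a\alpha=F_t(a^*)R^t_{a^*}\alpha$, and the first factor is nonnegative too.
\end{proof}

\subsubsection*{The reference measure}
Let $B^t(\tau)$ be the sum of the first $n(\tau,t)-n_-$ of a sequence of independent variables $\e(G-2)$, with $\Pb(G=l)=2^{-l}$ for $l\ge1$. These are the height increments of the walk. Let $B$ be a Brownian motion with $B(-L)=0$, and
\[
\Delta=\e+\sup\{|B^t(\tau)-B(\tau')|:|\tau-\tau'|\le2\e^2\}.
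\]
By \cite{KMT} and the Gaussian tail of the increments of $B$, the two can be coupled so that
\begin{equation}\label{eqKMT}
\Pb(\Delta>C\delta+\e x)\le Ce^{-cx},\qquad x\ge0.
\end{equation}
This remains true on any time interval of length at most $1/\e$. Let $\mu$ be the product of Lebesgue measure $\dx z$ and of this coupling. For $\xi=(z,B,B^t)$ set
\[
\Gamma_\xi=z+B,\qquad\Gamma^t_\xi=\lfloor z\rfloor_\e+B^t,
\]
where $\lfloor\cdot\rfloor_\e$ rounds down to the lattice $\e(\Z+t/2)$ of heights. We identify a sequence of positions with the step function of its heights. Then $\Gamma$ has distribution $\Wi$ under $\mu$, and $h_t$ has the law of $\Gamma^t$ under $Z_t(\Gamma^t)\mu$.

We use Fredholm determinants of kernels with $\|k\|=\int\sup_{\xi'}|k(\xi,\xi')|\,\mu(\dx\xi)<\infty$. After a change of measure these are bounded kernels on a finite measure space, so the classical theory applies \cite[Section~3.4]{AGZ}. The norm is submultiplicative and dominates the operator norm on $L^1(\mu)$. The determinant is multiplicative and, by Hadamard's inequality, Lipschitz on bounded sets. If it is not zero, $\Id-k$ is invertible.

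\subsubsection*{The limit objects}
For $w>\max\{0,-\nu\}$ let
\[
\Phi(\nu,r)=\frac1{2\pi\I}\int_{w+\I\R}e^{W^3/3+\nu W^2-rW}\dx W=e^{2\nu^3/3+\nu r}\mathrm{Ai}(r+\nu^2).
\]
It solves $\partial_\nu\Phi=\partial_r^2\Phi$. Let $(y_-,y_+)$ contain the support of $f$, and let $\mathsf B$ be a Brownian motion with $\mathsf B(y_-)=\zeta$. Define
\begin{equation}\label{eqK}
K(\tau,u;\tau',u')=\int\dx\zeta\,\Phi(y_--\tau,u+\zeta)\,\E\big[\Phi(\tau'-y_+,u'+\mathsf B(y_+))\Id_{[\sup(\mathsf B+f)>0]}\big].
\end{equation}
This is the kernel of \cite{MQR}. By the heat equation it does not depend on $y_\pm$. We write $A(v,u)=K(L,v;-L,u)$.

For a large constant $\kappa$, put $\Omega(z)=e^{-z}$ for $z\in[0,\infty)$ and $\Omega(z)=e^{\kappa|z|^{3/2}}$ for all other complex $z$. For functions and measures on $\R^2$ we use the norms
\[
\|R\|_\Omega=\sup_{u,v}\frac{|R(v,u)|}{\Omega(v)\Omega(u)},\qquad|H|_\Omega=\int\Omega(u)\Omega(v)\,|H|(\dx u,\dx v).
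\]
Proposition~\ref{PropKernel} below gives $\|A\|_\Omega\le C$.

For $\gamma\in C(I)$ let $E_\gamma=\{\xi:\max(\Gamma_\xi-\gamma)>0\}$, and let $H_\gamma$ be the image of $\mu|_{E_\gamma}$ under $\xi\mapsto(\Gamma_\xi(-L),\Gamma_\xi(L))$. If $\gamma\ge-s$ with $s\ge1$, then on $E_\gamma$ both endpoints exceed $-s-\operatorname{osc}B$. Therefore
\begin{equation}\label{eqMass}
|H_\gamma|_\Omega\le e^{Cs^{3/2}},
\end{equation}
and $\gamma\mapsto H_\gamma$ is continuous in this norm.

Let $F(\gamma)$ be the Fredholm determinant of the kernel $\Id_{E_\gamma}(\xi)A(\Gamma_\xi(L),\Gamma_{\xi'}(-L))$. This kernel has finite norm after conjugation by $\Omega(z)$. If $F(\gamma)\ne0$, its resolvent gives a function $R_\gamma$ with $\|R_\gamma\|_\Omega<\infty$ and
\begin{equation}\label{eqRes}
R_\gamma=A+AH_\gamma R_\gamma=A+R_\gamma H_\gamma A,\qquad R_\gamma-R_{\tilde\gamma}=R_\gamma(H_\gamma-H_{\tilde\gamma})R_{\tilde\gamma}.
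\end{equation}
In analogy with \eqref{eqZt}, we set
\[
\cR(\gamma)=R_\gamma(\gamma(L),\gamma(-L)),\qquad Z(\gamma)=F(\gamma)\cR(\gamma).
\]

\section{Asymptotic analysis}\label{SectAnalysis}
We first deduce Theorems~\ref{ThmMain} and~\ref{ThmDensity} from Propositions~\ref{PropCompare}, \ref{PropDensity} and~\ref{PropResolvent} and the appendices. The proofs of the propositions do not use the theorems.

\begin{proof}[Proof of Theorem~\ref{ThmDensity}]
Let $f$ have compact support. By Proposition~\ref{PropDensity} the density is $Z$. Put $s=1+(\min\gamma)_-$. Lemma~\ref{LemTails}(a) gives $F(\gamma)\le Ce^{-cs^3}$, and Proposition~\ref{PropResolvent} gives $\|R_\gamma\|_\Omega\le e^{Cs^{5/2}}$. Both endpoints of $\gamma$ are at least $-s$, so
\begin{equation}\label{eqZbound}
Z(\gamma)\le Ce^{-cs^3-|\gamma(-L)|}.
\end{equation}
This bound does not depend on the support of $f$. By Lemma~\ref{LemCut}, the law for general $f$ is a limit in total variation of laws with compactly supported data, so the bound persists. Integrating over $\gamma(-L)$ gives the last assertion.
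\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
(a) Suppose first that $f=-\infty$ outside $[-J,J]$. We compare the probability densities $Z_t(\Gamma^t_\xi)$ and $Z(\Gamma_\xi)$ with respect to $\mu$. Take $\gamma=\Gamma_\xi$ and $s=1+(\min\gamma)_-$, and let $g$ be the sequence with heights $\Gamma^t_\xi$. The heights of $g^+$ are within $d=3\Delta$ of $\gamma$. By Proposition~\ref{PropResolvent}, we can apply Proposition~\ref{PropCompare}(b) with $\Lambda=e^{Cs^{5/2}}$.

If $(\delta+d)\Lambda\le1$, it gives $|Z_t-Z|\le C(\delta+d)\Lambda^2F(\gamma)e^{-z}$. Otherwise $(Z-Z_t)_+\le Z\le(\delta+d)\Lambda Z$. Since $F(\gamma)\le Ce^{-cs^3}$ and $z\ge-s$, in both cases
\[
(Z-Z_t)_+\le C(\delta+\Delta)e^{-|z|}.
\]
By \eqref{eqKMT} the integral of the right side is at most $C\delta$. Hence there are $\xi$ with law $Z_t\mu$ and $\xi'$ with law $Z\mu$ such that $\Pb(\xi\ne\xi')\le C\delta$. Put $h_t=\Gamma^t_\xi$ and $\h=\Gamma_{\xi'}$. When $\xi=\xi'$ their distance is at most $\Delta(\xi')$. By \eqref{eqKMT} and \eqref{eqZbound}, this exceeds $C\delta$ with probability at most $C\e$.

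For general $f$, apply this to the truncated profile of Lemma~\ref{LemCut}. By Lemma~\ref{LemTails}(a) and the coupling just built, both truncated processes stay above $-\log t$ on $I$ with probability at least $1-C\delta$. Lemma~\ref{LemCut} shows that they then coincide with $h_t$ and $\h$, up to a negligible event. Gluing the three couplings proves (a).

(b) Let $k=\lceil\frac1{10}\log(1/\e)\rceil$. By exclusion, $h_t(\tau+k\e^2)-h_t(\tau)\ge-k\e$ for all $\tau$. On an interval of length $k\e^2$, a Brownian increment is below $-3k\e$ with probability at least $ce^{-3k}\ge c\e^{3/10}$. There are at least $\e^{-2}/k$ disjoint such intervals in $I$. So one of them carries such an increment, except with probability $e^{-1/\e}$. By Theorem~\ref{ThmDensity} the same is true for $\h$, except with probability $Ce^{-1/\e}$. At one end of that interval $|h_t-\h|\ge k\e\ge\delta/10$.
\end{proof}

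We now turn to the estimates. Put $\mathrm e_w(r)=\max\{e^{-wr/2},e^{-2wr}\}$, and note that $\mathrm e_w(r+r')\le\mathrm e_w(r)\mathrm e_w(r')$. Let $C_1$ be any fixed constant. It will be chosen depending on $L$ only, and $\kappa$ is chosen after it.

\begin{lem}\label{LemPhi}
Let $\lambda\ge C_1+6$, $|\nu-\nu_0|\le2$, $w=\lambda+(\nu_0)_-$ and $P=\exp\big(-\tfrac12(\nu_0)_-^3+(\nu_0)_+\lambda^2+C\lambda^3\big)$.

(a) For complex $r$ and $l\le4$,
\[
|\partial_r^l\Phi(\nu,r)|\le C(w+|\operatorname{Im}r|)^lP\,e^{-w\operatorname{Re}r+(\operatorname{Im}r)^2/\lambda}.
\]

(b) Let $\lambda$ be fixed, $|\nu_0|\le2J$ and $r=u(n,d)$. If $\nu=\e^2(t/4-n)$, then
\[
|\e^{-1}S_n(d)-\Phi(\nu,r)|\le C\e(w+|\nu|)^4P\,\mathrm e_w(r).
\]
The same holds for $\bar S_n(d)$ if $\nu=\e^2(n-t/4)$ and $r\ge-(C_1+1)/\e$.
\end{lem}
\begin{proof}
For $W=w+\I\eta$ we have $\operatorname{Re}(W^3/3+\nu W^2)=w^3/3+\nu w^2-(w+\nu)\eta^2$. Here $w+\nu\ge\lambda-2$, and $w^3/3+\nu w^2\le\log P$ by Young's inequality. This gives (a).

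For (b), take $\rho=1-\e w$ and $\phi=-\e\eta$ in \eqref{eqS}. Let $p$ be the exponent of $1+q$. In both cases $p\le t/4+(C_1+1-\nu)\e^{-2}$. On the circle, $|1-q|$ is constant and $|1+q|\ge1+\e w$. So the derivative in $\cos\phi$ of the logarithm of the modulus of the integrand is
\[
\frac\rho2\Big(t-\frac{4p}{|1+q|^2}\Big)\ge\frac\rho2\cdot\frac{4\e^{-2}(w+\nu-C_1-1)}{(1+\e w)^2}\ge c\e^{-2}.
\]
The modulus is therefore at most $e^{-c\eta^2}$ times its value at $\eta=0$. Near $q=0$ the logarithm of the integrand is
\[
\e^{-3}(\operatorname{artanh}q-q)-\nu\e^{-2}\log(1-q^2)\pm r\e^{-1}\log(1\mp q)+\Or(|q|),
\]
with the upper signs for $S$ and the lower signs for $\bar S$. At $\eta=0$ we have $q=\e w$, and $w,|\nu|\le CJ$, so the modulus is at most $CP\mathrm e_w(r)/(1+|r|)$.

For $\e|W|\le1/10$ we have $q/\e=W+\Or(\e|W|^2)$. Hence the logarithm differs from $W^3/3+\nu W^2-rW$ by $\Or\big(\e(|W|^4+|\nu||W|^3+|r||W|^2)\big)$. Now use $|e^x-e^y|\le|x-y|\max\{|e^x|,|e^y|\}$ and integrate over $\eta$. The range $\e|W|>1/10$ is negligible by the Gaussian bounds.
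\end{proof}

\begin{prop}[Kernel estimates]\label{PropKernel}
Let $|\tau|,|\tau'|\le L+1$.

(a) $K$ is entire in $u,u'$. For complex $u,u'$, the kernel and its first derivatives in all four variables are bounded by $Ce^{-|u|-|u'|}\Omega(u)\Omega(u')$.

(b) If $\tau=\e^2(n-t/4)$, $\tau'=\e^2(n'-t/4)$, $u=u(n,x)$ and $u'=u(n',x')\ge-C_1/\e$, then
\[
|\e^{-1}\widehat K(n,x;n',x')-K(\tau,u;\tau',u')|\le C\delta\,\Omega(u)\Omega(u').
\]
\end{prop}
\begin{proof}
Let $k_i=\lceil i\e^{-2}\rceil$ and $y_i=k_i\e^2$, and call $[y_i,y_{i+1})$ block $i$. A path hits a block if $\mathsf B+f>0$ somewhere in it. For $i\le j$, let $E_{ij}$ be the event that blocks $i$ and $j$ are hit and no block between them is. The indicator that some block is hit equals $\sum_j\Id_{E_{jj}}-\sum_{i<j}\Id_{E_{ij}}$. By the heat equation, $K=\sum_jT_{jj}-\sum_{i<j}T_{ij}$, where
\[
T_{ij}=\int\dx\zeta\,\Phi(y_i-\tau,u+\zeta)\,\E_{\mathsf B(y_i)=\zeta}\big[\Phi(\tau'-y_{j+1},u'+\mathsf B(y_{j+1}));E_{ij}\big].
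\]

(a) Put $D=1+\max\{|i|,|j|\}$. Apply Lemma~\ref{LemPhi}(a) to the two factors, with $\nu_0=y_i-\tau$ and $\nu_0=\tau'-y_{j+1}$ and with parameters $\lambda,\lambda'$. Let $w,w'$ be the corresponding exponents. Since $i\le j$, one of the two values of $\nu_0$ is at most $-D+C$. Hence the product of the two constants $P$ is at most $\exp(-cD^3+C\lambda^3+C\lambda'^3)$.

Let $O$ be the larger of the oscillations of the path over blocks $i$ and $j$. On $E_{ij}$, both $\zeta$ and $\mathsf B(y_{j+1})$ exceed $-CD-O$, because $f\le CD$ on these blocks. Since $\E e^{xO}\le Ce^{Cx^2}$, the integration over the path costs a factor $e^{C(D+\lambda+\lambda')^2}$.

Take $\lambda=C_1+6$ if $u\ge0$, and $\lambda=C_1+6+|u|^{1/2}$ otherwise, and choose $\lambda'$ in the same way. Young's inequality gives $|T_{ij}|\le Ce^{-cD^3}e^{-|u|-|u'|}\Omega(u)\Omega(u')$ for $\kappa$ large. This is summable over $i,j$. Derivatives only add polynomial factors.

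(b) Put $\zeta_k=\e(Y_k+2k)$. The walk is above the barrier at time $k$ exactly when $\zeta_k+f_{k+1}>-2\e$. Split \eqref{eqKhat} according to the first block $j$ which is hit, and then write
\[
\Id_{[\text{no hit before block }j]}=1-\sum_{i<j}\Id_{[i\text{ is the last block hit before }j]}.
\]
With $QS_n=S_{n-1}$ this gives the same expansion for $\widehat K$, with terms
\[
T^t_{ij}=\sum_zS_{n-k_i}(x-z)\,\E_{Y_{k_i}=z}\big[\bar S_{n'-\sigma_j}(x'-Y_{\sigma_j});E^t_{ij}\big].
\]
Here $\sigma_j$ is the first hit in block $j$, and $D\le J+3$. We pass from $\e^{-1}T^t_{ij}$ to $T_{ij}$ in three steps, with $\lambda=\lambda'=C_1+6$. Let $O$ now include the oscillations of the walk. The bound on $\E e^{xO}$ still holds for $x\le c/\e$.

First, replace $\e^{-1}S$ and $\e^{-1}\bar S$ by $\Phi$, using Lemma~\ref{LemPhi}(b). This is allowed because $u'+\zeta_{\sigma_j}\ge-C_1/\e-CD$.

Second, replace $\Phi(\tau'-\sigma_j\e^2,u'+\zeta_{\sigma_j})$ by $\Phi(\tau'-y_{j+1},u'+\zeta_{k_{j+1}})$. The increments of $\zeta_k$ have mean $0$ and variance $2\e^2$. By Taylor's formula and the heat equation, one step changes the conditional expectation by at most $C\e^3D^4P\mathrm e_{w'}(u'+\zeta_k)$. There are at most $\e^{-2}+1$ steps.

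Third, write $\e\sum_z$ as an integral over $\zeta$, and couple the walk on $[y_i,y_{j+1}]$ with $\mathsf B$ as in \eqref{eqKMT}. The arguments of $\Phi$ change by at most $\Delta$. For given increments, a block is hit exactly when $\zeta$ exceeds a threshold. The thresholds of the two paths are both infinite or differ by at most $C\Delta$. In terms of $\zeta$, the event $E_{ij}$ is an interval, bounded by a maximum and a minimum of such thresholds. So $E_{ij}$ and $E^t_{ij}$ differ on a set of $\zeta$ of measure at most $C\Delta$.

In all three steps, the positions of the paths at which the functions are evaluated exceed $-CD-O-C\Delta$. By Cauchy--Schwarz and \eqref{eqKMT}, the total error is at most
\[
C\delta\,e^{-cD^3+CD^2}\mathrm e_w(u)\,\mathrm e_{w'}(u'),\qquad6\le w,w'\le CD.
\]
This is at most $C\delta e^{-cD^3/2}\Omega(u)\Omega(u')$. Summing over $i,j$ finishes the proof.
\end{proof}

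From now on $M=\lfloor t/2-2n_-+C_0\e^{-2}\rfloor$ with a large constant $C_0$, and $C_1=C_0+5L$.

\begin{prop}[Comparison]\label{PropCompare}
Let $\gamma\in C(I)$, $\gamma\ge-s$ and $s\ge1$. Let $a$ be a barrier whose heights are within $d\le1$ of $\gamma$.

(a) For fixed $\gamma$, $F_t(a)\to F(\gamma)$ as $t\to\infty$ and $d\to0$.

(b) Suppose that $F(\gamma)\ne0$, that $\Lambda\ge(1+\|R_\gamma\|_\Omega)^2e^{Cs^{3/2}}$, and that $(\delta+d)\Lambda\le1$. If $u(n_+,x)$ and $u(n_-,x')$ are within $d$ of $\gamma(L)$ and $\gamma(-L)$, then
\[
\Big|\frac{F_t(a)}{F(\gamma)}-1\Big|+e^{\gamma(-L)}\big|\e^{-1}R^t_a(x,x')-\cR(\gamma)\big|\le(\delta+d)\Lambda.
\]
\end{prop}
\begin{proof}
In both parts we may assume $s\le\log(1/\e)$. Let $A_t(v,u)$ be $\e^{-1}A^\sharp$ written in terms of heights, and let $u_M=u(n_-,M)=-C_0/\e+\Or(\e)$. For $u\ge u_M$, $A_t$ agrees with $\e^{-1}\widehat K(n_+;n_-)$. For $u<u_M-m\e$ it vanishes. In between, $|A_t(v,u)|\le3^me^{C\e^{-3/2}}\Omega(v)$ by Proposition~\ref{PropKernel}, since the absolute values in a column of $Q^{-m}$ sum to $3^m$.

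Put $\omega(u)=\Omega(u)$ for $u\ge u_M$ and $\omega(u)=4^m\Omega(u)$ otherwise. Then, for lattice $v$ and real $u$,
\begin{equation}\label{eqAt}
|A_t(v,\lfloor u\rfloor_\e)-A(v,u)|\le C\delta\,\Omega(v)\omega(u).
\end{equation}
Let $E=E_\gamma$. Let $E_t$ be the set where $\Gamma^t_\xi$ exceeds the height of $a$ somewhere and $\lfloor z\rfloor_\e\ge u_M-m\e$. Write $v=\Gamma_\xi(L)$ and $v^t=\Gamma^t_\xi(L)$. Then $F(\gamma)=\det(\Id-k)$ and $F_t(a)=\det(\Id-k_t)$ with
\[
k(\xi,\xi')=\Id_E(\xi)\frac{\omega(z)}{\omega(z')}A(v,z'),\qquad k_t(\xi,\xi')=\Id_{E_t}(\xi)\frac{\omega(z)}{\omega(z')}A_t(v^t,\lfloor z'\rfloor_\e).
\]
Put $V=\omega(z)\big(\Id_E\Omega(v)+\Id_{E_t}\Omega(v^t)\big)$. By \eqref{eqAt} and the bound on the derivative of $A$,
\begin{equation}\label{eqV}
|k|+|k_t|\le CV,\qquad|k_t-k|\le CV\,(\delta+\Delta+\Id_{E\triangle E_t}).
\end{equation}

Consider first $z<u_M$. To contribute, the path must rise by at least $|z|/2$. For the walk, only $|z|\le C/\e$ matters, and the probability is at most $Ce^{-cC_0\e^{-2}}$. For $B$ it is at most $Ce^{-cz^2}$. Here $c$ does not depend on $C_0$. For $C_0$ large these bounds beat both $4^m$ and $\Omega$, so this region contributes $\Or(e^{-\e^{-2}})$.

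Now let $z\ge u_M$. The walk descends by at most $m\e$. Hence, on $E$ or $E_t$ respectively, both endpoints of the path exceed $-s-2-O$, where
\[
O=\max\big\{\operatorname{osc}B,\ \min\{\operatorname{osc}B^t,C/\e\}\big\}.
\]
The variable $O$ has Gaussian tails, uniformly in $t$. Thus both $\sup_zV$ and $\int V\dx z$ are at most $e^{C(s+O)^{3/2}}$. For given $B$ and $B^t$, the sets $E$ and $E_t$ are half-lines in $z$ whose endpoints differ by at most $d+\Delta$. Cauchy--Schwarz now gives
\begin{equation}\label{eqkk}
\|k\|+\|k_t\|\le e^{Cs^{3/2}},\qquad\|k_t-k\|\le(\delta+d+\|\Delta\|_2)\,e^{Cs^{3/2}}.
\end{equation}
The first bound uses only that the heights of $a$ exceed $-s-1$. Since $\|\Delta\|_2\le C\delta$, part (a) follows.

For (b), the operator $(\Id-k)^{-1}-\Id$ has the kernel $k$ with $A$ replaced by $R_\gamma$. Its norm is therefore at most $\|R_\gamma\|_\Omega e^{Cs^{3/2}}$. The identity
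\[
F_t(a)/F(\gamma)=\det\big(\Id-(\Id-k)^{-1}(k_t-k)\big)
\]
gives the first estimate. For the second, write $\cR(\gamma)=A(\gamma(L),\gamma(-L))+\langle\varphi,(\Id-k)^{-1}\psi\rangle$, where
\[
\varphi(\xi)=A(\gamma(L),z)/\omega(z),\qquad\psi(\xi)=\Id_E(\xi)\,\omega(z)A(v,\gamma(-L)).
\]
The same formula gives $\e^{-1}R^t_a(x,x')$ in terms of $A_t$, $k_t$ and the analogous $\varphi_t,\psi_t$. The bounds which led to \eqref{eqkk} show that
\begin{align*}
\|\varphi\|_\infty+e^{\gamma(-L)}\|\psi\|_1&\le e^{Cs^{3/2}},\\
\|\varphi_t-\varphi\|_\infty+e^{\gamma(-L)}\|\psi_t-\psi\|_1&\le(\delta+d)e^{Cs^{3/2}}.
\end{align*}
A Neumann series for $(\Id-k_t)^{-1}$ around $(\Id-k)^{-1}$ concludes the proof.
\end{proof}

\begin{prop}[The limit density]\label{PropDensity}
Let $f\in\cF_L$ have compact support.

(a) $F(\gamma)=\Pb(\h\le\gamma\text{ on }I)>0$ for all $\gamma\in C(I)$.

(b) The law of $\h|_I$ is $Z\,\Wi$.

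(c) $\cR$ is continuous and nonnegative. If $\tilde\gamma\le\gamma$ have the same endpoints, then $\cR(\gamma)\le\cR(\tilde\gamma)$.
\end{prop}
\begin{proof}
Keep $f$ fixed and let $t\to\infty$. The rescaled initial conditions converge to $f$ in the sense of local convergence of hypographs. By the convergence theorem and the uniform H\"older bound of \cite[Sections~3 and~4]{MQR}, $h_t\to\h$ in distribution, uniformly on $I$.

By Proposition~\ref{PropCompare}(a), $\Pb(\h<\gamma)\le F(\gamma)\le\Pb(\h\le\gamma)$. Since $F$ is continuous, this proves the formula in (a). Positivity follows from Lemma~\ref{LemTails}(c). In particular $R_\gamma$ exists, and by \eqref{eqRes} it is continuous in $\gamma$.

Let $\Psi$ be a bounded Lipschitz functional which vanishes on paths of norm larger than $s$. Then $\E\Psi(h_t)=\int\Psi(\Gamma^t)Z_t(\Gamma^t)\,\dx\mu$, and only $|z|\le s+1$ contributes. By Proposition~\ref{PropCompare}(b) and \eqref{eqKMT}, $Z_t(\Gamma^t)-Z(\Gamma)\to0$ in measure on this set. Moreover, $Z_t$ is the first Fredholm minor of $k_t$, bordered by $\varphi_t$ and $\psi_t$. So \eqref{eqkk} and Hadamard's inequality bound it in terms of $s$, wherever $\Psi(\Gamma^t)\ne0$. Bounded convergence gives $\E\Psi(\h)=\int\Psi Z\,\dx\Wi$, which proves (b).

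For (c), by continuity we may take $\gamma,\tilde\gamma$ piecewise linear. Round their values at the $m+1$ equally spaced points of $I$ down to the lattice. For large $t$ this gives strictly decreasing sequences of positions $g\le\tilde g$ with the same endpoints. Proposition~\ref{PropFinite}(c) gives $0\le\cR_t(g)\le\cR_t(\tilde g)$, and Proposition~\ref{PropCompare}(b) allows us to pass to the limit.
\end{proof}

\begin{prop}[Resolvent bound]\label{PropResolvent}
Let $f\in\cF_L$ have compact support, and let $\gamma\in C(I)$ satisfy $\gamma\ge-s$ with $s\ge1$. Then $\|R_\gamma\|_\Omega\le e^{Cs^{5/2}}$.
\end{prop}
\begin{proof}
We may assume that $s$ is large. We first bound one entry of the resolvent by a probabilistic argument, and then all entries by analyticity.

\textbf{Step 1. If $-s-1<\gamma<-s+2$, then $\cR(\gamma)\le e^{Cs^2}$.} Denote by $F',\cR',Z',\Wi'$ the objects belonging to $I'=[-L-1,L+1]$. Extend $\gamma$ to a path $\bar\gamma$ on $I'$ by attaching independent Brownian motions at its two ends. By Proposition~\ref{PropDensity}(b), $Z(\gamma)=\E Z'(\bar\gamma)$ for $\Wi$-almost every $\gamma$. By continuity it suffices to treat these $\gamma$.

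Let $\mathcal G$ be the set of paths on $I$ with values in $[-s-3,-s-2]$. Its measure $\Wi(\mathcal G)>0$ does not depend on $s$. Given $\gamma_1\in\mathcal G$, define $\gamma'$ on $I'$ as follows. On $I$ it equals $\gamma_1$. On each of the two outer intervals it equals $\bar\gamma$ minus the linear function which makes it continuous and vanishes at $\pm(L+1)$. Then $\gamma'\le\bar\gamma\le\gamma'+5$, and $\gamma'$ and $\bar\gamma$ have the same endpoints. Since $F'$ increases and $\cR'$ decreases,
\[
Z'(\bar\gamma)\le F'(\gamma'+5)\,\cR'(\gamma')=\frac{F'(\gamma'+5)}{F'(\gamma')}\,Z'(\gamma').
\]
Put $\sigma=1+(\min\gamma')_-$. By Lemma~\ref{LemTails}(d) and (c),
\[
\frac{F'(\gamma'+5)}{F'(\gamma')}\le\Big(\frac{F'(\gamma')}{F'(\gamma'-\sigma)}\Big)^{5/\sigma}\le e^{C\sigma^2}.
\]
Now integrate over $\gamma_1$ with respect to $\Wi|_{\mathcal G}$. The outer parts of $\gamma'$ are Brownian motions with drifts in $[0,5]$. By Cameron--Martin, the distribution of $\gamma'$ has density at most $\exp(C\|\gamma'\|_{I'})$ with respect to $\Wi'$. As $Z'\Wi'$ is the law of $\h$, we get
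\[
Z(\gamma)\le C\,\E\big[e^{X};\ \h|_I\in\mathcal G\big],\qquad X=C\big(1+(\min_{I'}\h)_-^2+(\max_{I'}\h)_+\big).
\]
Lemma~\ref{LemTails}(a) and (b) give $\Pb(X>x)\le Ce^{-cx^{3/2}}$. Lemma~\ref{LemTails}(c) gives $F(\gamma)\ge ce^{-Cs^3}$. Hence $\E[e^X;X>C's^2]\le F(\gamma)$ for a large constant $C'$. Also $\Pb(\h|_I\in\mathcal G)\le F(\gamma)$. Therefore $Z(\gamma)\le C(e^{C's^2}+1)F(\gamma)$, as claimed.

\textbf{Step 2. Entries above the endpoints.} Let $\gamma\ge-s$, $u\ge\gamma(-L)$ and $v\ge\gamma(L)$. Put
\[
\gamma_p(\tau)=\max\{\gamma(\tau),\ u-p(\tau+L),\ v-p(L-\tau)\}.
\]
For large $p$ this path has endpoints $u,v$. By dominated convergence $|H_{\gamma_p}-H_\gamma|_\Omega\to0$, so $\cR(\gamma_p)\to R_\gamma(v,u)$. Do the same with the constant path $-s$. Proposition~\ref{PropDensity}(c) and Step~1 give
\begin{equation}\label{eqQuad}
0\le R_\gamma(v,u)\le R_{-s}(v,u),\qquad\sup_{[-s,-s+1]^2}|R_{-s}|\le e^{Cs^2}.
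\end{equation}

\textbf{Step 3. Propagation from a square.} Let $\gamma\ge-s$, and suppose that $|R_\gamma|\le M_0$ on a unit square inside $[-2s^{3/2},2s^{3/2}]^2$. We claim that
\begin{equation}\label{eqProp}
\Theta:=1+\|R_\gamma\|_\Omega\le(1+M_0)\,e^{Cs^{5/2}}.
\end{equation}
By \eqref{eqRes}, $R_\gamma=A+AH_\gamma A+AH_\gamma R_\gamma H_\gamma A$. By \eqref{eqMass} and Proposition~\ref{PropKernel}(a), $R_\gamma$ is therefore entire, and
\[
|R_\gamma(v,u)|\le\Theta\,e^{Cs^{3/2}-|u|-|v|}\,\Omega(u)\Omega(v).
\]
Take $\rho=C's^{3/2}$ with $C'$ large. At real points outside $[-\rho,\rho]^2$ we then have $|R_\gamma|\le\frac14\Theta\,\Omega(u)\Omega(v)$. For complex $|u|,|v|\le10\rho$ we have $|R_\gamma|\le M_1:=\Theta e^{C\rho^{3/2}}$.

Let $\varphi$ be entire with $|\varphi|\le M_1$ on the disc of radius $10\rho$, and let $I_0\subset[-\rho,\rho]$ be a unit interval. Interpolate $\varphi$ at $N$ points of $I_0$ with spacing $1/N$. On $[-\rho,\rho]$, the absolute values of the Lagrange polynomials sum to at most $(4\rho N)^{N-1}/(N-1)!\le(C\rho)^N$. Hermite's formula bounds the remainder by $2(2/9)^NM_1$. Thus
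\[
\sup_{[-\rho,\rho]}|\varphi|\le(C\rho)^N\sup_{I_0}|\varphi|+2\cdot4^{-N}M_1.
\]
Apply this in $u$ with $N_1$ points and then in $v$ with $N_2$ points. On $[-\rho,\rho]^2$ we obtain
\[
|R_\gamma|\le(C\rho)^{N_1+N_2}M_0+2\big((C\rho)^{N_2}4^{-N_1}+4^{-N_2}\big)M_1.
\]
Choose $N_2$ of order $\rho^{3/2}$ and $N_1$ of order $\rho^{3/2}\log\rho$, so that the last term is at most $\frac14\Theta e^{-2\rho}$. Since $\Omega\ge e^{-\rho}$ on $[-\rho,\rho]$, we find
\[
\Theta\le1+\tfrac14\Theta+M_0\exp(C\rho^{3/2}\log^2\rho).
\]
As $\rho^{3/2}$ is of order $s^{9/4}$, this proves \eqref{eqProp}.

\textbf{Step 4. Conclusion.} By \eqref{eqQuad} and \eqref{eqProp}, the proposition holds for the constant path $-s$. Next let $-s\le\gamma\le U:=s^{3/2}$. Then \eqref{eqQuad} bounds $|R_\gamma|$ on $[U,U+1]^2$ by $\|R_{-s}\|_\Omega$, and \eqref{eqProp} gives the proposition for $\gamma$.

Finally let $\gamma\ge-s$ be arbitrary. Choose a constant $s_0$ with $\|A\|_\Omega|H_{s_0}|_\Omega\le1/2$. If $\min\gamma\ge s_0$, then \eqref{eqRes} gives $\|R_\gamma\|_\Omega\le C$. Otherwise put $\tilde\gamma=\min\{\gamma,U\}$. A path in $E_{\tilde\gamma}\setminus E_\gamma$ exceeds $U$ at some point and is below $s_0$ at another. Hence
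\[
|H_{\tilde\gamma}-H_\gamma|_\Omega\le\E\big[e^{C(\operatorname{osc}B)^{3/2}};\ \operatorname{osc}B\ge U-s_0\big]\le Ce^{-cs^3}.
\]
Since $\|R_{\tilde\gamma}\|_\Omega\le e^{Cs^{5/2}}$, the second identity in \eqref{eqRes} gives $\|R_\gamma\|_\Omega\le2\|R_{\tilde\gamma}\|_\Omega$.
\end{proof}

\section{About the finite-dimensional distributions}\label{SectFDD}
We now prove Theorem~\ref{ThmFDD}.

\subsubsection*{General initial data}
For a given $B$, the condition $|\max_i(z+B(\tau_i)-s_i)|\le\eta$ confines $z$ to an interval of length $2\eta$. By Theorem~\ref{ThmDensity}, therefore, $\Pb(|\max_i(\h(\tau_i)-s_i)|\le\eta)\le C\eta$. Together with Theorem~\ref{ThmMain}(a), this gives $d_t\le C\delta$.

The variable $h_t(\tau_1)$ is tight, uniformly in $f$, and lives on a lattice of spacing $\e$. So it has an atom of mass at least $c\e$. Since $\h(\tau_1)$ has no atoms, $d_t\ge c\e/2$.

\subsubsection*{The half-flat initial condition}
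The logarithm entered through Proposition~\ref{PropKernel}(b) and through $\|\Delta\|_2$. We remove it from both. As before, we first truncate, so that $f=0$ on $[0,J]$.

\emph{The kernel.} Take $k_0=0$ in \eqref{eqKhat}. Then $\sigma$ is the first $k\le J\e^{-2}$ with $\zeta_k\ge-\e$. Let $V_t(\zeta)$ be $\e^{-1}$ times the expectation in \eqref{eqKhat}, for $\zeta_0=\zeta$. We claim that for any fixed large $\lambda$, after enlarging $\kappa$,
\begin{equation}\label{eqRefl}
V_t(\zeta)=\Phi(\tau',u'+|\zeta|)+\Or(\e)\,\Omega(u')e^{-\lambda|\zeta|/2}.
\end{equation}
For $\zeta\ge-\e$ this is Lemma~\ref{LemPhi}. For $\zeta<-\e$ we have $\zeta_\sigma=-\e$, because the upward steps are at most $\e$. So Lemma~\ref{LemPhi} allows us to replace $\e^{-1}\bar S$ by $\Phi(\tau'-\sigma\e^2,u'-\zeta_\sigma)$. The process $\Phi(\tau'-k\e^2,u'-\zeta_k)$ is a martingale up to the Taylor errors in the proof of Proposition~\ref{PropKernel}. We stop it at $\sigma$ or at $\lfloor J\e^{-2}\rfloor$.

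Until then $\zeta_k\le0$. Hence the bounds of Lemma~\ref{LemPhi} at time $y=k\e^2$ are at most a constant times $e^{-cy^3}\Omega(u')e^{\lambda\zeta_k/2}$. By Doob's inequality, the maximum of the last factor up to time $y$ has expectation at most $Ce^{\lambda\zeta/2+Cy}$. Summing the errors, and adding the term of order $e^{-cJ^3}$ from the final time, gives \eqref{eqRefl}.

The same argument applies to the expectation in \eqref{eqK}. Choose $\lambda$ so large that $e^{-\lambda|\zeta|/2}$ beats the exponential growth in $\zeta$ of the other factor. The sum \eqref{eqKhat} is then a Riemann sum for \eqref{eqK}, up to an error of order $\e$. Thus Proposition~\ref{PropKernel}(b) holds with $\e$ in place of $\delta$.

\emph{The barrier.} Let $\gamma(\tau_i)=s_i$ and $\gamma=+\infty$ elsewhere, and put $s=1+(\min_is_i)_-$. This $\gamma$ is an increasing limit of continuous paths above $-s$. Hence Propositions~\ref{PropDensity}(a) and~\ref{PropResolvent} extend to it.

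In the proof of Proposition~\ref{PropCompare}, the two paths are now compared only at $\tau_1,\dots,\tau_k$ and $L$. By Rio's theorem \cite{Rio}, a sum of i.i.d.\ centered variables with finite fourth moment can be coupled with a Gaussian of the same variance, with an $L^2$ error bounded independently of the number of terms. Applying this to the $k+1$ increments replaces $\|\Delta\|_2$ in \eqref{eqkk} by $C_k\e$. We obtain
\[
|F_t(a)-F(\gamma)|\le C_k\e\,e^{Cs^{5/2}}F(\gamma)\le C_k'\e,
\]
provided that $s\le s_*$, where $C_k\e e^{Cs_*^{5/2}}=1$. If $s>s_*$, both probabilities are bounded by one-point probabilities at level $1-s_*$. These are $\Or(\e)$, by the case just treated and Lemma~\ref{LemTails}(a). The same one-point bound and Lemma~\ref{LemCut} remove the truncation. This proves $d_t\le C_kt^{-1/3}$.\qed

\appendix
\section{Tail estimates for the limit process}\label{AppTails}
Write $\cL(y,\tau)=\cL(y,0;\tau,1)$ for the directed landscape. We use the following known facts.
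\begin{itemize}
\item $\h(\tau)=\sup_y(f(y)+\cL(y,\tau))$ in law, as a process \cite{NQR}.
\item The landscape satisfies metric composition, has independent increments in time, and is invariant under KPZ scaling and shears \cite{DOV}.
\item On any unit square, the supremum of $|\cL(y,\tau)+(y-\tau)^2|$ exceeds $s$ with probability at most $Ce^{-cs^{3/2}}$ \cite[Lemma~10.2 and Corollary~10.7]{DOV}.
\item $\cL(y,\cdot)$ is a parabolic Airy$_2$ process. Given its values at finitely many points, it stochastically dominates the Brownian bridges between them \cite{CH}.
\item $\cL$ is the scaling limit of exponential last passage percolation \cite{DV}.
\item The Tracy--Widom laws satisfy $\log F_\beta(-s)\sim-\beta s^3/24$ as $s\to\infty$ \cite{RRV}.
\end{itemize}

\begin{lem}\label{LemTails}
For $f\in\cF_L$ and $s\ge1$:
\begin{itemize}
\item[(a)] $\Pb(\min_I\h\le-s)\le Ce^{-cs^3}$;
\item[(b)] $\Pb(\max_I\h\ge s)\le Ce^{-cs^{3/2}}$;
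\item[(c)] $\Pb(\max_I\h\le-s)\ge ce^{-Cs^3}$;
\item[(d)] $r\mapsto\Pb(\h\le\gamma+r\text{ on }I)$ is log-concave for every $\gamma\in C(I)$.
\end{itemize}
\end{lem}
\begin{proof}
(a) We have $\h\ge\cL(y_0,\cdot)-L$ for some $y_0\in I$. Bound this process at $\Or(s)$ points of spacing at most $1/s$ by the tail of $F_2$. A bridge between two such points drops by $s/2$ with probability at most $e^{-s^3/4}$.

(b) This is a union bound over unit squares.

(d) Last passage times are convex increasing functions of the weights, and the weights have a log-concave density. Impose $f(y)+\cL(y,\tau)\le\gamma(\tau)+r$ at finitely many pairs $(y,\tau)$, with $\cL$ replaced by rescaled passage times. This defines a convex set in the weights and $r$. By Pr\'ekopa's theorem \cite{Pre}, its probability is log-concave in $r$. The property passes to the scaling limit and then to all pairs. See \cite{BKM} for related log-concavity results.

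(c) By Harris' inequality for the weights, events of the above form are positively correlated. Since $f\le\max\{L+Ly,L-Ly\}$, it suffices to treat linear $f$, and by shear invariance $f=0$.

Let $\mathfrak m=\max_I\h$ be attained at $\tau_*$. The value at the origin at time $1+\theta$ is at least $\mathfrak m+\cL(\tau_*,1;0,1+\theta)$, and the landscape after time $1$ is independent of $\h$. Hence
\[
F_1\big(-2^{5/3}(1+\theta)^{-1/3}s\big)\le\Pb(\mathfrak m\le-s)+F_2\big(\theta^{-1/3}(-s+L^2/\theta)\big).
\]
For a small absolute constant $\theta$ and large $s$, the last term is at most half of the left side. This gives (c) for large $s$, and monotonicity gives it for all $s\ge1$.
\end{proof}

\section{Cutoff of the initial data}\label{AppCut}
For $f\in\cF_L$, let $h^J_t$ and $\h^J$ belong to the profile equal to $f$ on $[-J,J]$ and to $-\infty$ elsewhere.

\begin{lem}\label{LemCut}
In the natural couplings, outside an event of probability $Ce^{-cJ}$, we have on $I$
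\[
\h^J\le\h\le\max\{\h^J,-\log t\},\qquad h_t^J\le h_t\le\max\{h_t^J,-\log t\}.
\]
\end{lem}
\begin{proof}
For $\h$ this is a union bound over the unit squares with $|y|\ge J-1$.

For the TASEP, attach the clocks to the labels. The dynamics then commutes with minima (the envelope property \cite{Sep}). So $x_n(t)=\min_{j\le n}x^{(j)}_n(t)$, where $x^{(j)}$ starts from the step configuration $b_j-k+j$, $k\ge j$. It suffices to show that, for $n_-\le n\le n_+$, no $j$ with $|y|\ge J-1$, where $y=j\e^2$, produces a height above $-\log t$.

Put $l=n-j+1$. Such a height requires the $l$-th particle of $x^{(j)}$ to make fewer than $p=\lceil t/2-l+C|y|/\e\rceil$ jumps. This is impossible unless $p\ge1$, which leaves $\Or(t^2)$ pairs $(n,j)$, all with $|y|\le C/\e$. For these pairs $|l-p|\ge|y|\e^{-2}$ and $l+p\le t$. Therefore
\[
(\sqrt l+\sqrt p)^2=2(l+p)-\frac{(l-p)^2}{(\sqrt l+\sqrt p)^2}\le t+\frac{C|y|}\e-\frac{y^2}{4\e}\le t-\frac{y^2}{5\e},
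\]
and so $\sqrt t-\sqrt l-\sqrt p\ge cy^2\e^{1/2}$.

The time of the $p$-th jump has the law of $\|X\|^2$, where $X$ is an $l\times p$ standard complex Gaussian matrix \cite[Proposition~1.4]{Joh}. Moreover, $\Pb(\|X\|>\sqrt l+\sqrt p+r)\le e^{-r^2}$, see \cite[Section~6.2]{AS}. Each pair thus has probability at most $e^{-cy^4\e}\le e^{-cJ}$, and a union bound finishes the proof.
\end{proof}

\end{document}
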